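# The monotone depth of connectivity is ½ log² n

Claude

*Autonomous unpublished manuscript*

**Abstract.** Volkov showed in 2008 that directed reachability has monotone circuits of depth $(\frac12+o(1))\log^2 n$, half the depth of repeated squaring. We prove that this is optimal. The matching size bound $n^{(1/2-o(1))\log n}$ holds even for monotone switching networks and for monotone span programs over every field. By a different method, we prove the same sharp depth bound for deciding whether an undirected graph is connected. For that problem the best previous bound was the $\Omega(\log^2 n/\log\log n)$ of Goldmann and Håstad. We also attain the optimal depth with explicit circuits of polynomial size.

## 1. Introduction

Logarithms are base 2. Monotone circuits and formulas use AND and OR gates of fan-in two. The size of a formula is its number of leaves. We consider three functions of the edges of an $n$-vertex graph:

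- STCONN: a directed graph has a path from $s$ to $t$.
- USTCONN: an undirected graph has a path from $s$ to $t$.
- CONN: an undirected graph is connected.

A *monotone switching network* is an undirected multigraph with two terminals and edges labelled by variables. It accepts if the edges with true labels connect the terminals. A *monotone span program* of size $M$ consists of $M$ vectors labelled by variables and a nonzero target vector. It accepts if the vectors with true labels span the target.

A circuit of depth $D$ gives a formula of size at most $2^D$. A formula of size $M$ gives a network with $M$ edges, and such a network gives a span program of size $M$ over any field [KW93].

### Previous results

**Upper bounds.** Repeated squaring, as in Savitch's theorem, gives depth $(1+o(1))\log^2n$. Volkov [V08] obtained $(\frac12+o(1))\log^2 n$ non-constructively and $(\frac78+o(1))\log^2 n$ explicitly.

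**Lower bounds for $s$–$t$ connectivity.** Karchmer and Wigderson [KW90] proved depth $\Omega(\log^2n)$ for USTCONN. For STCONN, Potechin [P17] placed the monotone switching network size between $n^{\frac1{16}\log n-O(1)}$ and $n^{\log n+O(1)}$. Span program bounds of $n^{\Omega(\log n)}$ were proved over the reals in [RPRC16] and over all fields in [PR18]. The underlying lifting theorem was sharpened in [dR+20]; see the survey [dRGR22].

These lifting arguments give each of the $k$ positions of a path its own block of about $n/k$ vertices. On such layered graphs, repeated squaring has depth
$$\log k\cdot\log(n/k)+O(\log n)\le\tfrac14\log^2n+O(\log n).$$
So no improvement of the gadget can take that approach past the constant $\frac14$.

**Lower bounds for CONN.** Yao [Y94] proved depth $\Omega(\log^{3/2}n/\log\log n)$. Goldmann and Håstad [GH98] proved $\Omega(\log^2n/\log\log n)$, and $\Omega(\log^2 n)$ for circuits of polynomial size. To my knowledge, the order of growth without a size restriction has remained open.

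### New results

**Theorem 1.** Let $h\ge1$, $k=2^h$ and $N\ge12k$. Consider directed graphs on $s$, $t$ and $N$ further vertices. Suppose a monotone span program, over any field, accepts every $s$–$t$ path with $k$ internal vertices and rejects every graph with no $s$–$t$ path. Then its size is at least
$$\frac{(N/6)^{h+1}}{(h+1)!\;2^{h(h+1)/2}}.$$

**Theorem 2.** A monotone formula on undirected $n$-vertex graphs that accepts every Hamiltonian cycle and rejects every disconnected graph has size at least
$$2^{\frac12\log^2n-O(\log n\log\log n)}.$$

**Theorem 3.** For $2\le k\le n$ one can construct, in time $n^{O(1)}$, a monotone circuit that accepts every directed graph with an $s$–$t$ path of length at most $k$, rejects every graph with no $s$–$t$ path, and has depth at most
$$\log n\log k-\tfrac12\log^2k+O(\log n+\log k\log\log n).$$

**Main Corollary.** Each of the following equals $\frac12\log^2n\pm O(\log n\log\log n)$:

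1. the monotone depth, and the logarithm of the monotone formula size, of each of CONN, USTCONN and STCONN;
2. the logarithm of the monotone switching network size of STCONN;
3. the logarithm of the monotone span program size of STCONN, over any field.

*Proof.* USTCONN is obtained from STCONN by identifying opposite arcs, and CONN is an AND of $n-1$ instances of USTCONN. So Theorem 3 with $k=n$ gives all the upper bounds, and Theorem 2 gives the lower bounds in (1). Theorem 1 with $N=n-2$ and $h=\lfloor\log(N/12)\rfloor$ gives the lower bounds in (2) and (3).

In (2) one may count either nodes or edges. Keeping a spanning forest for each label leaves at most $n^2$ edges per node. ∎

Theorem 1 with $h=\log k-O(1)$ also shows that Theorem 3 is optimal for every $k$, up to its error term.

The two lower bounds need different methods, because the undirected problems have span programs of polynomial size. Section 2 proves Theorem 1 by counting dimensions. Sections 3 and 4 prove Theorem 2 by a probabilistic argument. Section 5 proves Theorem 3.

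## 2. Directed reachability: proof of Theorem 1

Every function on a Boolean cube, with values in a field, is a unique multilinear polynomial. We write $y^T=\prod_{v\in T}y_v$, and $[T]F$ for the coefficient of $y^T$ in $F$.

### 2.1 A polynomial that loses a variable at every scale

The following lemma refines the degree bound of Buss and Pitassi for the induction principle [BP98], in the "algebraic gap" form of [RPRC16, PR18]. The refinement is that the lost variables come from a small family $\mathcal B$.

**Lemma 4.** Let $h\geq 1$ and $k=2^h$. There are a multilinear $g\in\mathbb Z[z_1,\dots,z_k]$ and a family $\mathcal B$ of at most $2^{h(h+1)/2-1}$ subsets of $[k]$, each of size $h+1$, with these properties.

- (a) The coefficient of $z_1\cdots z_k$ in $g$ is 1.
- (b) $g$ vanishes if $z_1=0$ or $z_k=1$.
- (c) For each $1\le i<k$ there is a multilinear $g_i$ that agrees with $g$ at all Boolean points with $(z_i,z_{i+1})=(1,0)$. Each monomial of $g_i$ is disjoint from some member of $\mathcal B$.

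*Proof.* For $h=1$ take $g=z_1(z_2-1)$, $g_1=-1$ and $\mathcal B=\{\{1,2\}\}$.

To pass from $h$ to $h+1$, split the variables into halves $z',z''$. Put $a=\prod_j z'_j$, $b=\prod_j(z''_j-1)$ and
$$g^+=g(z')\,b+a\,g(z'')-g(z')g(z'').$$
A member of $\mathcal B^+$ consists of a member of $\mathcal B$ in one half and any one position in the other half. Thus $|\mathcal B^+|\le2^{h+1}|\mathcal B|$, which gives the required bound.

The top coefficient of $g^+$ is $1+1-1=1$, and (b) is immediate. For (c) there are three cases.

If the pair $(1,0)$ straddles the two halves, then $g(z')=g(z'')=0$ by (b). So $g^+=0$.

If the pair lies in the first half, then $a=0$, so $g^+$ agrees with $g_i(z')\,(b-g(z''))$. The second factor has top coefficient 0. Hence each of its monomials omits a position of the second half.

If the pair lies in the second half, then $b=0$, so $g^+$ agrees with $(a-g(z'))\,g_{i-k}(z'')$. The same reasoning applies. ∎

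### 2.2 From a span program to polynomial identities

Let the program have vectors $\omega_1,\dots,\omega_M$ and target $\omega$. Extending the field does not change the function computed. We may therefore identify the set $V$ of $N$ non-terminal vertices with a subset of the field.

For $y\in\{0,1\}^V$ put $y_s=1$ and $y_t=0$. Say that an arc $(u,v)$ *crosses* $y$ if $(y_u,y_v)=(1,0)$. The graph of all non-crossing arcs is rejected. So there is a linear functional $\varphi_y$ with $\varphi_y(\omega)=1$ that vanishes on every vector labelled by a non-crossing arc. Define $f_r(y)=\varphi_y(\omega_r)$. Then $f_r(y)=0$ unless the label of $\omega_r$ crosses $y$.

Let $\mathcal X$ be the set of $k$-tuples of distinct elements of $V$. For $x\in\mathcal X$ the path $s,x_1,\dots,x_k,t$ is accepted. Applying the functionals $\varphi_y$ gives an identity of functions
$$1=\sum_r\alpha_rf_r,$$
in which only vectors labelled by arcs of this path occur.

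Multiply this identity by $G_x(y)=g(y_{x_1},\dots,y_{x_k})$. By (b), the terms belonging to the first and last arcs vanish. By (c), in a term belonging to $(x_i,x_{i+1})$ we may replace $g$ by $g_i$.

Let $\mathcal H$ be the family of subsets of $[k]$ that contain a member of $\mathcal B$, and put $T(x,S)=\{x_j:j\notin S\}$. We have shown that
$$G_x\in\operatorname{span}\{\,y^{T(x,S)}f_r:\ S\in\mathcal H,\ r\in[M]\,\}.\tag{1}$$

### 2.3 Recovering the order of the path

A monomial records only a set of vertices. The key step is to recover their order without dividing $V$ into layers.

For $x\in\mathcal X$, define a linear map $\Psi_x$ from functions on $\{0,1\}^V$ to functions on $\mathcal X$ by
$$(\Psi_xF)(x')=\big([\{x'_1,\dots,x'_k\}]F\big)\cdot\prod_{i\ne j}(x'_i-x_j).$$
The product runs over ordered pairs. It vanishes exactly when some vertex of $x$ occurs in $x'$ at a different position.

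By (a), $\Psi_xG_x$ is a nonzero multiple of the indicator function of $x$. So the $|\mathcal X|$ functions $\Psi_xG_x$ are linearly independent.

**Lemma 5.** Fix $r\in[M]$, a set $S\subseteq[k]$ of size $\sigma\ge1$, and the entries $x_j$ for $j\notin S$. As the other entries of $x$ vary, the functions $\Psi_x(y^{T(x,S)}f_r)$ span a space of dimension at most $\sigma^\sigma$.

*Proof.* The set $T=T(x,S)$ is fixed, and every monomial of $y^Tf_r$ contains $T$. So if $\Psi_x(y^Tf_r)$ is nonzero at $x'$, then each $x_j$ with $j\notin S$ occurs in $x'$. Because of the product, it occurs at position $j$.

For such $x'$, the factors $x'_i-x_j$ with $i\notin S$ do not depend on $x'$. Therefore $\Psi_x(y^Tf_r)$ is a scalar multiple of
$$x'\longmapsto Q(x')\prod_{i,j\in S,\ i\ne j}(x'_i-x_j),$$
where
$$Q(x')=\mathbf 1[x'_j=x_j\text{ for all }j\notin S]\cdot\big([\{x'_1,\dots,x'_k\}](y^Tf_r)\big)\cdot\prod_{i\in S,\ j\notin S}(x'_i-x_j).$$

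The function $Q$ depends only on the fixed data. The remaining product is a polynomial in the $\sigma$ variables $x'_i$, $i\in S$, of degree less than $\sigma$ in each. Such polynomials form a space of dimension $\sigma^\sigma$. ∎

Write $(N)_j=N(N-1)\cdots(N-j+1)$. Apply $\Psi_x$ to (1) and count dimensions using Lemma 5:
$$(N)_k\le M\sum_{S\in\mathcal H}(N)_{k-|S|}\,|S|^{|S|}.$$

Put $d=h+1$. We use three estimates:

- $(N)_k/(N)_{k-\sigma}\ge(N-k)^\sigma$.
- $\mathcal H$ has at most $|\mathcal B|\,k^{\sigma-d}/(\sigma-d)!$ members of size $\sigma$.
- $\sigma^\sigma/(\sigma-d)!\le e^\sigma d!\binom\sigma d\le(2e)^\sigma d!$.

Since $N\ge12k$, we have $2ek/(N-k)\le\frac12$ and $2e/(N-k)\le6/N$. Hence
$$1\le M|\mathcal B|\,d!\Big(\frac{2e}{N-k}\Big)^d\sum_{j\ge0}\Big(\frac{2ek}{N-k}\Big)^j\le2M|\mathcal B|\,d!\,(6/N)^d.$$
As $2|\mathcal B|\le2^{h(h+1)/2}$, Theorem 1 follows. ∎

## 3. Finding a hidden crossing

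This section proves the communication lower bound behind Theorem 2. Colours are now $\pm1$.

Let $U$ be a set of $N$ points and let $k=2^h$. The *hidden crossing distribution* on triples $(x,i,y)$ is defined as follows. Choose a uniformly random tuple
$$x=(u_1,\dots,u_{k-1},v_1,\dots,v_{k-1})$$
of distinct points of $U$. Independently choose a uniform $i\in\{0,\dots,k-1\}$. Then choose $y\in\{\pm1\}^U$ uniformly subject to
$$(y(u_j),y(v_j))=\begin{cases}(+1,-1)&\text{if }j\le i,\\(-1,+1)&\text{if }j>i.\end{cases}\tag{2}$$
One player sees $x$, the other sees $y$, and they want to find $i$.

**Proposition 6.** Let $N$ be sufficiently large, $\ell=\log N$, and $1\le h\le\ell-4\log\ell-2$. Consider $M$ pairwise disjoint rectangles $R=X_R\times Y_R$ of pairs $(x,y)$, with labels $i_R\in\{0,\dots,k-1\}$. Suppose that with probability at least $\gamma=\ell^{-3}$, the pair $(x,y)$ lies in a rectangle with label $i$. Then
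$$\log M\ge h\ell-\tfrac12h^2-O(\ell\log\ell).$$

We will reveal $x$ one point at a time, closing in on $i$, and follow the conditional density of $Y_R$. Disjointness forces this density to grow by a factor of about $2^a$ during the last $2^a$ steps, for every $a$. The next lemma shows that such growth is unlikely for a fixed rectangle. Its proof uses the entropy argument for Chang's inequality [IMR14].

**Lemma 7.** Let $2\le\lambda\le\ell$. Consider the colourings of $m$ points in which exactly $pm$ points have colour $c$, where $\frac12(1-1/\ell)\le p<1$. Let $Y$ be a subset of density $\delta>0$. Choose a uniformly random point $v$, and let $\xi\delta$ be the density of $Y$ conditional on $y(v)=c$. Then
$$\mathbb E\,\xi=1,\qquad \mathbb E\,\xi^\lambda\le1+\frac{\lambda^22^\lambda}{m}\ln\frac{m+1}{\delta}.$$

*Proof.* Let $q_v=\Pr_{y\in Y}[y(v)=c]$. Then $\xi=q_v/p$ and $\sum_vq_v=pm$, so $\mathbb E\xi=1$.

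The product measure of bias $p$ gives probability at least $1/(m+1)$ to having exactly $pm$ points of colour $c$. So the relative entropy of the uniform distribution on $Y$ with respect to this measure is at most $K=\ln((m+1)/\delta)$. Superadditivity of relative entropy and Pinsker's inequality give $2\sum_v(q_v-p)^2\le K$. Thus
$$\mathbb E(\xi-1)^2\le K/(2p^2m).$$

Since $0\le\xi\le1/p$, Taylor's theorem gives
$$\xi^\lambda\le1+\lambda(\xi-1)+\tfrac12\lambda^2p^{2-\lambda}(\xi-1)^2.$$
Take expectations and use $p^{-\lambda}\le2^\lambda(1-1/\ell)^{-\ell}\le4\cdot2^\lambda$. ∎

*Proof of Proposition 6.* We may assume $M\le2^{\ell^2}$.

**Step 1: fix the number of points of each colour.** Rule (2) is balanced. So the number $r$ of points coloured $+1$ is independent of $(x,i)$, with mean $N/2$ and variance at most $N/4$. By Chebyshev's inequality, $|r-N/2|\le N/(8\ell)$ except with probability at most $16\ell^2/N\le\gamma/2$.

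Fix such an $r$ for which the conditional success probability is at least $\gamma/2$. From now on all colourings have exactly $r$ points of colour $+1$.

Note that $2k\le N/(2\ell^4)$. After the colours of at most $2k$ points are prescribed, at least $N/2$ points remain, and each colour occupies at least a fraction $\frac12(1-1/\ell)$ of them. So Lemma 7 applies at every step below.

**Step 2: define the densities.** Call $j\in\{1,\dots,k-1\}$ *interior* to an interval $I\subseteq\{0,\dots,k-1\}$ if $j-1,j\in I$. If $j$ is not interior to $I$, then (2) prescribes the same colours for $u_j,v_j$ for all $i\in I$.

Fix a rectangle $R$. For $0\le a\le h$, let $I_a$ be the dyadic interval of size $2^a$ containing $i_R$. Reveal a uniformly random $x$ in stages $a=h,h-1,\dots,1$. Stage $a$ reveals the points $u_j,v_j$ for which $j$ is interior to $I_a$ but not to $I_{a-1}$. There are $2^a$ such points, and we reveal them one at a time in a fixed order.

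Give each revealed point the colour prescribed by (2) with $i=i_R$. Let $\delta_\nu$ be the density of $Y_R$ among the colourings that obey the first $\nu$ prescriptions. By Lemma 7, $(\delta_\nu)$ is a martingale.

Let $\beta_a=\beta_a(R,x)$ be its value just before stage $a$, and let $\beta_0$ be its final value. The success probability is
$$\frac1k\sum_R\mathbb E_x\big[\mathbf 1[x\in X_R]\,\beta_0(R,x)\big]\ge\frac\gamma2.\tag{3}$$

**Step 3: the densities must grow.** Put $\tau=2^{-\ell^2}/N^2$ and $\eta=\gamma/(8\ell)$. Call $(R,x)$ *good* if

- (A) $\delta_\nu\ge\tau$ for every $\nu$, and
- (B) $\beta_0\ge\eta2^a\beta_a$ for every $1\le a\le h$.

The martingale property gives $\mathbb E_x[\beta_0\,\mathbf 1[\delta_\nu<\tau]]\le\tau$. So pairs violating (A) contribute at most $MN\tau\le1/N\le\gamma/8$ to (3).

For (B), fix $x$, $a$ and a dyadic interval $I$ of size $2^a$. The rectangles with $x\in X_R$ and $i_R\in I$ have disjoint sets $Y_R$. Their values $\beta_a(R,x)$ are the measures of these sets under a single probability distribution, so they sum to at most 1. Hence the values $\beta_0(R,x)$ of those violating (B) at $a$ sum to at most $\eta2^a$.

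Sum over the $k/2^a$ intervals and over $a$. Pairs violating (B) contribute at most $h\eta\le\gamma/8$ to (3). Since $\beta_0\le1$, we conclude that
$$\sum_R\Pr_x[(R,x)\text{ is good}]\ge\gamma/4.\tag{4}$$

**Step 4: such growth is rare.** For $1\le a\le h$ put $\lambda_a=\ell-a-4\log\ell$, so that $2\le\lambda_a\le\ell$. Put $\lambda_{h+1}=0$. For fixed $R$ define
$$Z=\prod_{a=1}^h(\beta_{a-1}/\beta_a)^{\lambda_a}$$
if (A) holds, and $Z=0$ otherwise.

For large $N$ we have $\ln((N+1)/\tau)\le\ell^2$. Consider a step of stage $a$ that starts at density $\delta_\nu\ge\tau$. By Lemma 7, the conditional expectation of $(\delta_{\nu+1}/\delta_\nu)^{\lambda_a}$ is at most
$$1+\frac{\ell^4\,2^{\lambda_a}}{N/2}=1+2^{1-a}.$$
Stage $a$ has $2^a$ steps. Therefore $\mathbb E Z\le e^{2h}$.

If $(R,x)$ is good, summation by parts and (B) give
$$\log Z=\sum_{a=1}^h(\lambda_a-\lambda_{a+1})\log\frac{\beta_0}{\beta_a}
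\ge\sum_{a=1}^h(\lambda_a-\lambda_{a+1})(a+\log\eta)
=\sum_{a=1}^h\lambda_a-\lambda_1\log\frac1\eta.$$
Markov's inequality now bounds each term of (4), and we obtain
$$\log M\ge\sum_{a=1}^h\lambda_a-\ell\log\frac1\eta-2h\log e-\log\frac4\gamma
=h\ell-\tfrac12h^2-O(\ell\log\ell).\qquad∎$$

## 4. Undirected connectivity: proof of Theorem 2

Let $n$ be large and let the formula have $M$ leaves. We may assume $M\le2^{\log^2n}$.

For each non-constant colouring $y$, the graph of all monochromatic edges is disconnected, so the formula rejects it. We apply the Karchmer–Wigderson correspondence [KW90] to a Hamiltonian cycle $C$ and this graph. Starting at the output, go at each OR gate to the first child that accepts $C$. At each AND gate, go to the first child that rejects the graph of $y$.

This partitions the pairs $(C,y)$ into at most $M$ rectangles, one for each leaf reached. Each rectangle is labelled by an edge that lies in all of its cycles and is bichromatic in all of its colourings.

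There is an obstacle to applying Proposition 6. It needs many randomly coloured vertices outside $x$. A spanning cycle must visit these vertices, which creates many unwanted bichromatic edges. We hide the random vertices in a background where a small formula cannot reliably find those edges.

### 4.1 The distribution

Put $L=2\lceil\log^2n\rceil+10$ and $w=16L$. Let $k=2^h$ be the largest power of two not exceeding $n/\log^9n$. Reserve $3w$ vertices $s_a,t_a,t'_a$ for $a\in[w]$, and let $\Omega$ be the set of other vertices.

Choose the following uniformly and independently:

- a sequence of $w(2k-2)$ distinct vertices of $\Omega$, divided into tuples $x^a=(u^a_1,\dots,u^a_{k-1},v^a_1,\dots,v^a_{k-1})$ for $a\in[w]$;
- indices $i_1,\dots,i_w\in\{0,\dots,k-1\}$;
- a map $\pi:\Omega\to[w]$;
- a vector $c\in\{\pm1\}^w$ with $\sum_ac_a=0$.

The vertices of $\Omega$ outside the tuples are *fillers*. There are at least $n/2$ of them. Given $\varepsilon\in[0,1]$, put each filler in a set $F$ independently with probability $\varepsilon$.

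**The cycle.** The Hamiltonian cycle $C$ visits the following vertices, for $a=1,\dots,w$ in turn:
$$s_a,\ u^a_1,\dots,u^a_{k-1},\ t_a,\ (\text{the fillers in }\pi^{-1}(a)\text{, in increasing order}),\ t'_a,\ v^a_1,\dots,v^a_{k-1}.$$
*Track $a$* consists of the path from $s_a$ to $t_a$ and the path from $t'_a$ to $s_{a+1}$, where $s_{w+1}=s_1$. Number the edges of each of these two paths $0,\dots,k-1$ in order.

**The colouring.** Define $y$ as follows.

- Set $y(s_a)=+1$ and $y(t_a)=y(t'_a)=c_a$.
- If $c_a=+1$, colour all of $x^a$ with $+1$. If $c_a=-1$, colour $x^a$ by rule (2) with $i=i_a$.
- A filler $v\notin F$ gets colour $c_{\pi(v)}$. Fillers in $F$ get independent uniform colours.

The colouring is never constant. If $c_a=+1$, track $a$ has no bichromatic edge. If $c_a=-1$, its bichromatic edges are exactly the two numbered $i_a$.

Let $P(\varepsilon)$ be the probability that the rectangle containing $(C,y)$ is labelled by a track edge. When $\varepsilon=0$, all other edges of $C$ are monochromatic. So $P(0)=1$.

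### 4.2 The noise stays hidden

**Lemma 8.** $P\big(1/(4L^2)\big)\ge\frac12$.

*Proof.* We approximate $P$ by a low-degree polynomial and bound its derivative. This strategy comes from Razborov's work on disjointness [R03].

Fix the tuples $x^a$ and the indices $i_a$. This determines the fillers and the track edges. Fix a rectangle $X\times Y$ labelled by a track edge.

Let $A(\pi)$ indicate that $C\in X$. Let $B_c(z)$ indicate that $Y$ contains the colouring given by $z$ on the fillers and by the above rules, with vector $c$, elsewhere. Expand $B_c$ in its Fourier series. The conditional probability of the rectangle is
$$\mathbb E_\pi\Big[A(\pi)\ \mathbb E_c\sum_S(1-\varepsilon)^{|S|}\widehat B_c(S)\prod_{v\in S}c_{\pi(v)}\Big],\tag{5}$$
where $S$ ranges over sets of fillers.

The terms with $|S|<L$ form a polynomial in $\varepsilon$ of degree less than $L$. Write the rest of (5) as $\mathbb E_\pi[A(\pi)E(\pi)]$.

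Let $c'$ be an independent copy of $c$, and put $\rho=\frac1w\sum_ac_ac'_a$. Both vectors are balanced, so
$$\mathbb E_\pi\prod_{v\in S}c_{\pi(v)}\prod_{v\in S'}c'_{\pi(v)}=\mathbf 1[S=S']\,\rho^{|S|}.$$
By Cauchy–Schwarz and Parseval's identity,
$$\mathbb E_\pi E(\pi)^2=\mathbb E_{c,c'}\sum_{|S|\ge L}(1-\varepsilon)^{2|S|}\widehat B_c(S)\widehat B_{c'}(S)\rho^{|S|}\le\mathbb E|\rho|^L.$$

The number $\rho$ is the mean of $c'$ over the $w/2$ coordinates where $c_a=+1$. Hoeffding's inequality for sampling without replacement gives $\Pr[|\rho|\ge\frac12]\le2e^{-w/16}$. Hence
$$\mathbb E|\rho|^L\le2^{-L}+2e^{-L}\le4\cdot2^{-L}.$$
It follows that $|\mathbb E_\pi[A(\pi)E(\pi)]|\le2^{1-L/2}\le1/(16M)$.

Sum over the rectangles, and average over the tuples and indices. We obtain a polynomial $q$ of degree less than $L$ with $|P-q|\le\frac1{16}$ on $[0,1]$.

In particular $|q-\frac12|\le\frac9{16}$ on $[0,1]$. The Markov brothers' inequality says that a polynomial of degree at most $L$, bounded in absolute value by $b$ on $[0,1]$, has derivative bounded by $2L^2b$ there. So $|q'|\le\frac98L^2$, and
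$$P\big(1/(4L^2)\big)\ge P(0)-\tfrac2{16}-\tfrac9{32}>\tfrac12.\qquad∎$$

### 4.3 Extracting a hidden crossing

Set $\varepsilon=1/(4L^2)$. By Lemma 8, there is an $a$ such that the label lies on track $a$ with probability at least $1/(2w)$. Whenever this happens, $c_a=-1$ and the label has number $i_a$.

Let $U$ consist of $F$ and the vertices of $x^a$. By Chebyshev's inequality, $|U|\ge\varepsilon n/4$ except with probability at most $8/(\varepsilon n)\le1/(4w)$. We can therefore fix values of
$$U,\quad\pi,\quad c,\quad(x^b,i_b)_{b\ne a}$$
such that $|U|\ge\varepsilon n/4$, $c_a=-1$, and the label lies on track $a$ with conditional probability at least $1/(4w)$.

Under this conditioning, all choices of $x^a$ within $U$ are equally likely, because they all give the same value of $|F|$. The index $i_a$ and the colours on $F$ remain uniform and independent. So $(x^a,i_a,y|_U)$ has exactly the hidden crossing distribution on $U$.

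Moreover, $C$ is now a function of $x^a$, and $y$ is fixed outside $U$. The formula's rectangles thus give disjoint rectangles of pairs $(x^a,y|_U)$.

In each rectangle, discard the tuples $x^a$ for which the labelling edge is not on track $a$. Split the remaining tuples according to the number of that edge, and use this number as the new label. We obtain at most $kM$ disjoint rectangles that identify $i_a$ with probability at least $1/(4w)$.

Put $N=|U|$ and $\ell=\log N$. Since $N=\Omega(n/\log^4n)$ and $k\le n/\log^9n$, for large $n$ we have $h\le\ell-4\log\ell-2$ and $1/(4w)\ge\ell^{-3}$. Both $h$ and $\ell$ equal $\log n-O(\log\log n)$. Proposition 6 gives
$$\log(kM)\ge h\ell-\tfrac12h^2-O(\ell\log\ell)=\tfrac12\log^2n-O(\log n\log\log n).$$
Since $\log k\le\log n$, this proves Theorem 2. ∎

## 5. Explicit optimal circuits: proof of Theorem 3

We use Volkov's idea of discarding vertices as the path lengths grow. A single short seed selects the vertex sets at all scales.

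Add isolated vertices so that $n=2^m$. Identify the vertex set with both $\{1,\dots,n\}$ and $\mathrm{GF}(2^m)$. Put $c=\lceil\log(m+1)\rceil$ and $r_j=\max(1,2^{j-c})$ for $0\le j\le m+1$.

**The vertex sets.** Let $\pi(v)=av+b$, with $a\ne0$, be a random affine permutation. Suppose $r_j\ge2$, and take any set of $r_j$ vertices. The number of its elements with $\pi(v)\le2n/r_j$ has mean 2 and variance at most 2. So this number is zero with probability at most $\frac12$.

We use the standard hitting property of expander walks [AKS87]. Given a set of $n^{O(1)}$ seeds, one can list in polynomial time $n^{O(1)}$ tuples of $q=O(\log n)$ seeds with the following property. For any set containing at most half the seeds, at most an $n^{-3}$ fraction of the tuples lie entirely inside it.

Take the affine permutations as seeds. For each listed tuple $(\pi_1,\dots,\pi_q)$ define the decreasing sets
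$$U_j=\{s,t\}\cup\{v:\ \min_i\pi_i(v)\le2n/r_j\}.$$
Then $|U_j|=O(m^2n/2^j)$, and $U_j$ contains all vertices when $r_j=1$.

Fix a simple $s$–$t$ path. A union bound over at most $n(m+2)$ subpaths shows that some listed tuple is *good* for it: for every $j$, any $r_j$ consecutive vertices of the path include a member of $U_j$.

**The circuit.** For each tuple, let $A_0$ be the adjacency matrix with ones on the diagonal. For $u,v\in U_{j+1}$ put
$$A_{j+1}(u,v)=\bigvee_{z\in U_j}A_j(u,z)\wedge A_j(z,v).$$
Let $J=\lceil\log k\rceil+1\le m+1$. The circuit outputs the OR of $A_J(s,t)$ over all tuples. It accepts only if there is an $s$–$t$ path.

**Correctness.** Take a simple $s$–$t$ path of length at most $k$ and a tuple that is good for it. Define $d_0=1$ and $d_{j+1}=2d_j-r_j+1$. We claim that $A_j(u,v)=1$ whenever $u,v\in U_j$ and $v$ follows $u$ on the path at distance at most $d_j$.

This holds for $j=0$. For the inductive step, let the distance be $D\le d_{j+1}$. If $D\le d_j$, take $z=u$. Otherwise there are $2d_j-D+1\ge r_j$ consecutive vertices between $u$ and $v$ that are within distance $d_j$ of both. One of them lies in $U_j$ and serves as $z$. This proves the claim.

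By induction, $d_j\ge2^j(1-j2^{-c-1})$. Hence $d_J\ge2^{J-1}\ge k$, and the circuit accepts.

**Depth.** The circuit is constructed in polynomial time. Its depth is at most
$$O(m)+\sum_{j<J}\big(m-j+O(\log m)\big)=\log n\log k-\tfrac12\log^2k+O(\log n+\log k\log\log n).\qquad∎$$
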